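\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\A}{\mathcal L}
\newcommand{\AI}{\mathcal L^{-1}}
\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\step}[2]{\smallskip\noindent$\bullet~$\textsc{Step #1. }\textit{#2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{\bf Extinction at the Sobolev Exponent for\\ Singular Nonlocal Diffusions\\ on Bounded Domains}
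\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the extinction behaviour of all bounded nonnegative solutions of $\partial_tu=-\A u^m$ on a smooth bounded domain, at the Sobolev exponent $m=m_s=\frac{N-2s}{N+2s}$. Here $0<s<1$, and $\A$ is the Restricted Fractional Laplacian on an arbitrary domain or the Spectral Fractional Laplacian on a convex one. No symmetry and no bound on the initial energy are assumed.

Every solution approaches, uniformly in relative error, either one separable solution or a finite sum of separated, concentrating bubbles of comparable size. Bubble towers, clusters, boundary bubbles and bubbles on top of a stationary profile never occur. We determine the motion of the bubbles and deduce the optimal bound
\[
\|u(t)\|_\infty\le C(T-t)^{\frac{N+2s}{4s}}|\log(T-t)|^{\frac{N+2s}{2(N-2s)}}
\]
near the extinction time $T$.

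The proof starts from a subadditivity property of the dual equation, valid for general symmetric sub-Markovian operators. The same property gives convergence in relative error when $m>m_s$. For the spectral operator and smooth data it also gives an explicit extinction rate when $m<m_s$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Bounded nonnegative solutions of the Fractional Fast Diffusion Equation
\begin{equation}\label{FFDE}\tag{FFDE}
\partial_tu=-\A u^m,\qquad 0<m<1,
\end{equation}
on a bounded domain $\Omega\subset\RR^N$, with zero Dirichlet conditions, vanish at a finite time $T$. The operator $\A$ has order $2s$, and the main examples are the Dirichlet Fractional Laplacians. Bonforte, Ibarrondo and Ispizua \cite{BII} built the basic theory of this problem: well-posedness, smoothing effects, upper boundary estimates and extinction rates in integral norms. They left open the sharp boundary behaviour and the asymptotics as $t\to T^-$.

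The natural candidates for the asymptotics are the separable solutions $[(1-m)(T-t)]^{\frac1{1-m}}S^{\frac1m}$, where
\begin{equation}\label{LE}\tag{LE}
\A S=S^{1/m},\qquad 0<S\in L^\infty(\Omega).
\end{equation}
The associated variational problem is compact when $m>m_s=\frac{N-2s}{N+2s}$. At $m=m_s$, where \eqref{FFDE} is a fractional Yamabe flow, compactness fails and \eqref{LE} has no solution on star-shaped domains. This is the case that mainly concerns us.

\smallskip\noindent\textit{The local case.} For $\A=-\Delta$ and $m>m_s$, convergence to separable solutions is well understood \cite{BH,DKV,FS,BGV,BF}; see the survey \cite{BF2}. For $m=m_s$, Galaktionov and King \cite{GK} found a logarithmic correction to the extinction rate of radial solutions in a ball. Sire, Wei and Zheng \cite{SWZ} constructed solutions that concentrate at several points. Jin and Xiong obtained a bubble decomposition along sequences of times \cite{JX1}. For data below the energy of two bubbles, they proved convergence to a separable solution or to one bubble, with rates \cite{JX2}. For the critical semilinear heat equation see \cite{CdPM,KM}.

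\smallskip\noindent\textit{The nonlocal case.} Akagi and Salin \cite{AS} studied convergence to separable profiles in the energy norm. The critical flow on $\RR^N$ was treated in \cite{JX0}, and concentration for related elliptic problems in \cite{CKL}. We know of no published description of bubbling for \eqref{FFDE} on a bounded domain, even for radial solutions.

\smallskip\noindent\textbf{Main results: classification of extinction at $m=m_s$.} Theorem \ref{Thm.main} describes every solution, whatever its energy, at all times close to $T$ and uniformly up to the boundary. Compactness arguments alone allow a stationary profile plus an arbitrary configuration of bubbles, depending on the sequence of times. We show that the flow keeps only two possibilities: a single stationary profile, or separated bubbles of comparable size and nothing else. In the second case the scales obey a system of ODEs determined by the Green function. Theorems \ref{Thm.general} and \ref{Thm.below} collect what the method gives for the other exponents.

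\smallskip\noindent\textbf{About the proofs.} The analysis in \cite{JX1,JX2} uses boundary Schauder theory and the evolution equation of the scalar curvature. We use instead the dual equation and the Green function method of \cite{BV,BII}. There are three main steps.

First, concavity of $u^m$ makes the potentials $\AI u$ subadditive with respect to the data (Lemma \ref{Lem.sub}). This turns closeness in energy into closeness in relative error. Second, we estimate the error near each bubble by the interactions of \emph{that bubble alone} (Proposition \ref{Prop.local}). We can thus follow a bubble too small to be seen in the expansion of the energy. Third, the smallest bubble grows unless all scales are comparable, while the energy inequality prevents the product of the scales from growing. Together these two facts trap the configuration.

Several ingredients have a long history. Comparison of potentials goes back to Pierre \cite{Pi}, and reflection after a Kelvin transform to \cite{dFLN}. Bubble decompositions, energy expansions and the interaction matrix come from \cite{St,BaC,BLR}, and Brendle \cite{Br} exploited the sign of the interaction energy in the Yamabe flow. We also use truncated test functions as in \cite{BG}, an ODE argument in the spirit of \cite{MZ}, and the \L ojasiewicz--Simon method \cite{Si,FS}.

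\section{Preliminaries and main results}

\subsection{Main assumptions}

Throughout, $0<s<1$, $N>2s$, $\Omega$ is a bounded $C^{2,\alpha}$ domain and $\delta(x)={\rm dist}(x,\partial\Omega)$. We set
\[
p=\frac1m,\qquad q=\frac1{1-m},\qquad a=\frac{N-2s}2,\qquad 2^*=\frac{2N}{N-2s}.
\]
Functions on $\Omega$ are extended by zero, and integrals are over $\RR^N$ unless otherwise indicated.

\smallskip\noindent\textbf{Assumptions on $\A$.} The operator is self-adjoint in $L^2(\Omega)$ and sub-Markovian, in the sense of (A1)--(A2) of \cite{BII}. Its Dirichlet form is $\E$, with domain $H$. We write $\|v\|_H^2=\E(v,v)$ and $\|f\|_{H^*}^2=\int f\AI f$.

\smallskip\noindent\textbf{Assumptions on $\AI$.} For some $\gamma\in(0,1]$, the kernel of $\AI$ satisfies
\begin{equation}\label{K2}\tag{K2}
c\,\delta^\gamma(x)\delta^\gamma(y)\le\G(x,y)\le\frac{C}{|x-y|^{2a}}
\min\Big\{\frac{\delta(x)}{|x-y|},1\Big\}^\gamma\min\Big\{\frac{\delta(y)}{|x-y|},1\Big\}^\gamma .
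\end{equation}
We put $\G=0$ outside $\Omega\times\Omega$. Then $\AI$ is compact in $L^2$ and satisfies the Hardy--Littlewood--Sobolev (HLS) inequalities, and $H\subset L^{2^*}$. Moreover
\begin{equation}\label{boot}
\AI\delta^b\le C\delta^{\min\{b+s,\gamma\}}\qquad\text{for }0\le b\le\gamma .
\end{equation}
Indeed $\delta^b(y)\le\delta^b(x)+|x-y|^b$, and $\G(x,y)\le C\delta^\beta(x)|x-y|^{-2a-\beta}$ for $0\le\beta\le\gamma$. Take $\beta=\min\{s,\gamma\}$ for the first term and $\beta=\min\{b+s,\gamma\}$ for the second.

\subsection{The two Fractional Laplacians. Bubbles}\label{ssec.ops}

The Restricted (RFL) and Spectral (SFL) Fractional Laplacians are both given by
\begin{equation}\label{subord}
\A U=c_s\int_0^\infty(U-Q_rU)\frac{\rd r}{r^{1+s}}\qquad\text{in }\Omega .
\end{equation}
Here $Q_r$ is the heat semigroup of $\RR^N$ for the RFL and the Dirichlet heat semigroup of $\Omega$ for the SFL. Let $\E_0$ be the form of $(-\Delta)^s$ on $\dot H^s(\RR^N)$. Let $\I$ be the inverse of $(-\Delta)^s$, with kernel $\G_0(x,y)=c_{N,s}|x-y|^{-2a}$. We use the following standard facts; see \cite{BII,BSV,CS,CKL,MN,RS1}.
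\begin{itemize}\itemsep1pt
\item[(P1)] $\G$ is comparable to the right-hand side of \eqref{K2}, with $\gamma=s$ for the RFL and $\gamma=1$ for the SFL.
\item[(P2)] $H=\{v\in H^s(\RR^N):v=0\text{ outside }\Omega\}$. By \eqref{subord}, $\E(v,\psi)\ge\E_0(v,\psi)$ for $0\le v,\psi\in H$.
\item[(P3)] The regular part $\HH=\G_0-\G$ is positive. On compact subsets of $\Omega$, the function $\HH(x,\cdot)$ is bounded and Lipschitz, uniformly in $x\in\RR^N$.
\item[(P4)] $\AI$ maps bounded functions to H\"older continuous functions on $\RR^N$. Formula \eqref{subord} holds pointwise if $\A U$ is H\"older continuous and vanishes on $\partial\Omega$.
\end{itemize}

\noindent\textbf{Bubbles.} Let $m=m_s$, so that $p+1=2^*$. For $P=(\xi,\lambda)\in\RR^N\times(0,\infty)$ put
\[
B_P(x)=b_{N,s}\Big(\frac{\lambda}{\lambda^2+|x-\xi|^2}\Big)^a,\qquad (-\Delta)^sB_P=B_P^p,\qquad
\int B_P^p=\mathsf A\lambda^a,\qquad\int B_P^{p+1}=\mathsf I .
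\]
By \cite{CLO}, these are all the nontrivial solutions $0\le\psi\in L^{2^*}$ of $\psi=\I\psi^p$. For $\xi\in\Omega$ we define the projected bubble
\[
\widetilde B_P=\AI\big[B_P^p\chi_P\big],\qquad \chi_P=\chi_{\{|x-\xi|<\delta(\xi)/2\}}.
\]
For distinct points $\xi_1,\dots,\xi_k\in\Omega$, the interaction matrix $M(\xi)$ has entries
\[
M_{ii}=\HH(\xi_i,\xi_i),\qquad M_{ij}=-\G(\xi_i,\xi_j)\quad(i\ne j).
\]
By the Perron--Frobenius theorem, its least eigenvalue $\mu(\xi)$ is simple and has a positive eigenvector.

\subsection{The dual formulation. Known estimates}

For $0\le f\in L^\infty(\Omega)$, let $u=u_f$ be the gradient flow solution with datum $f$, which is also the minimal weak dual solution of \cite{BII}. Let $U=U_f=\AI u_f$, so that $\partial_tU=-u^m$. We take the following facts from \cite[Sections 2--5]{BII} and the Brezis--Komura theory \cite{Bz}.

The solution is bounded by $\|f\|_\infty$ and belongs to $W^{1,2}_{\rm loc}((0,\infty);L^2)$. Moreover $u(t)$ is the limit in $H^*$, as $n\to\infty$, of the $n$-th iterate of the scheme
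\begin{equation}\label{scheme}
U^j+h\,(u^j)^m=U^{j-1},\qquad U^j=\AI u^j,\qquad u^0=f,\qquad h=t/n,
\end{equation}
and $0\le u^j\le\|f\|_\infty$. For $0<t_0<t_1$ we have the almost representation formula
\begin{equation}\label{repr}
\frac{u^m(t_1)}{t_1^{mq}}\le q\,\frac{U(t_0)-U(t_1)}{t_1^q-t_0^q}\le\frac{u^m(t_0)}{t_0^{mq}}\qquad\text{a.e. in }\Omega .
\end{equation}
The extinction time $T=T(f)$ is finite, $T(cf)^q=c\,T(f)^q$ by scaling, and
\begin{equation}\label{known}
\|u(t)\|_{H^*}\le C_f(T-t)^q,\qquad \|u^m(t_1)\|_H\le\frac{C\|u(t_0)\|_{H^*}}{t_1-t_0}.
\end{equation}
Finally, integrating $\frac12\frac{\rm d}{{\rm d}t}\|u\|_{H^*}^2=-\|u\|_{1+m}^{1+m}$ with the help of HLS gives
\begin{equation}\label{Tbound}
T(f)^q\le C\|f\|_{H^*}\le C\|f\|_{1+m}\qquad\text{if }m\ge m_s .
\end{equation}
From now on $u$ has a datum $0\le u_0\in L^\infty(\Omega)$ with $u_0\not\equiv0$, and we write
\[
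\theta(t)=[(1-m)(T-t)]^{mq}.
\]

\subsection{Boundary behaviour and separable extinction}

\begin{theorem}[General operators]\label{Thm.general}
Let $\A$ be self-adjoint and sub-Markovian, and assume \eqref{K2}.
\begin{itemize}\itemsep1pt
\item[\rm(i)] For every $m\in(0,1)$ we have $u^m(t)\asymp\delta^\gamma$, locally uniformly in $t\in(0,T)$.
\item[\rm(ii)] If $m\ge m_s$, then
\[
\lim_{t\to T^-}\Big\|\frac{(1-m)(T-t)\,u^m(t)}{\AI u(t)}-1\Big\|_\infty=0 .
\]
\item[\rm(iii)] Suppose that $m>m_s$, or that $m=m_s$ and $\liminf_{t\to T^-}(T-t)^{-q}\|u(t)\|_\infty<\infty$. Then there is a solution $S$ of \eqref{LE} such that
\begin{equation}\label{separable}
\lim_{t\to T^-}\Big\|\frac{u^m(t)}{\theta(t)S}-1\Big\|_\infty=0 .
\end{equation}
\end{itemize}
\end{theorem}

By (i), the anomalous boundary behaviour anticipated in \cite{BII} does not occur for bounded solutions.

\subsection{Extinction at the Sobolev exponent}

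This is the main result of the paper.

\begin{theorem}[Classification of extinction]\label{Thm.main}
Let $m=m_s$. Let $\A$ be the RFL, or let $\A$ be the SFL and $\Omega$ be convex. Then exactly one of the following alternatives holds.

\smallskip\noindent{\rm(I)} \emph{Separable extinction.} Formula \eqref{separable} holds for a solution $S$ of \eqref{LE}.

\smallskip\noindent{\rm(II)} \emph{Bubbling.} There are $k\ge1$, $c>0$ and $C^1$ curves $P_i(t)=(\xi_i(t),\lambda_i(t))$ in $\Omega\times(0,\infty)$, defined for $t$ near $T$, such that
\begin{equation}\label{bubbling}
\lim_{t\to T^-}\bigg\|\frac{u^m(t)}{\theta(t)\sum_{i=1}^k\widetilde B_{P_i(t)}}-1\bigg\|_\infty=0
\end{equation}
and
\[
\lambda_i\to0,\qquad \lambda_i\ge c\lambda_j,\qquad\delta(\xi_i)\ge c,\qquad|\xi_i-\xi_j|\ge c\quad(i\ne j).
\]
Moreover, one of two cases occurs.
\begin{itemize}\itemsep1pt
\item[\rm(a)] $\xi(t)$ converges to a configuration $\xi^*$ with $\mu(\xi^*)>0$, and $|\log(T-t)|\,\lambda_i^{N-2s}\to\kappa_i^2$. Here $\kappa$ is the unique positive solution of
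\[
\kappa_i\,(M(\xi^*)\kappa)_i=\frac{(p-1)\mathsf I}{2(N+1)\mathsf A^2},\qquad i=1,\dots,k .
\]
\item[\rm(b)] $k\ge2$, $\mu(\xi(t))\to0$ and $|\log(T-t)|\,\lambda_i^{N-2s}\to\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}[Sharp extinction rate]\label{Cor.rate}
Under the assumptions of Theorem \ref{Thm.main}, the limit
\[
\lim_{t\to T^-}\frac{\|u(t)\|_\infty}{(T-t)^{\frac{N+2s}{4s}}\,|\log(T-t)|^{\frac{N+2s}{2(N-2s)}}}
\]
exists and is finite. It is positive exactly in case {\rm(II)(a)}. If $\Omega$ is star-shaped, every solution satisfies {\rm(II)}. If in addition $(\|u_0\|_{1+m}/\|u_0\|_{H^*})^{N/s}<2\mathsf I$, then {\rm(II)(a)} holds with $k=1$.
\end{corollary}

\begin{remark}
(i) The last condition holds for $u_0=B_P^p|_\Omega$ with $\xi\in\Omega$ and $\lambda$ small. Hence the power of the logarithm is optimal.

\noindent(ii) By the smoothing effects of \cite{BII}, the results extend to $0\le u_0\in L^r$ with $r>\frac{2N}{N+2s}$.

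\noindent(iii) For the SFL, convexity is used only to exclude concentration at the boundary, in Lemma \ref{Lem.bdry}.

\noindent(iv) We do not construct solutions with $k\ge2$. We leave open whether the degenerate case (b) occurs and, if it does, its exact rate and the convergence of its centres.
\end{remark}

\subsection{An extinction rate below the Sobolev exponent}

For $m<m_s$ we do not obtain a classification, but the method gives a rate that is independent of the dimension. We do not claim that it is sharp.

\begin{theorem}\label{Thm.below}
Let $\A$ be the SFL and $m\in(0,1)$. If $u_0\in C^2(\overline\Omega)$ vanishes on $\partial\Omega$, then
\[
\|u(t)\|_\infty\le C(T-t)^{\frac{1-s}{1-m}}\qquad\text{for }0<t<T .
\]
\end{theorem}

\section{Comparison of potentials. Proof of Theorems \ref{Thm.general} and \ref{Thm.below}}

\subsection{Subadditivity}

The scheme \eqref{scheme} obeys a comparison principle. For bounded $z,\bar z\ge0$,
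\begin{equation}\label{comp}
\AI z+hz^m\le\AI\bar z+h\bar z^m\qquad\Longrightarrow\qquad\AI z\le\AI\bar z .
\end{equation}
Indeed, let $\phi=\AI(z-\bar z)$. Then $z<\bar z$ on $\{\phi>0\}$, so $\|\phi_+\|_H^2\le\E(\phi,\phi_+)=\int(z-\bar z)\phi_+\le0$.

\begin{lemma}[Subadditivity]\label{Lem.sub}
Let $f,f_1,f_2\ge0$ be bounded, with $f\le f_1+f_2$. Then
\[
U_f(t)\le U_{f_1}(t_1)+U_{f_2}(t_2)\qquad\text{whenever}\quad t^q\ge t_1^q+t_2^q .
\]
In particular $U_f(t)\le U_{f_1}(t_1)$ if $t^q\ge t_1^q+T(f_2)^q$.
\end{lemma}

\begin{proof}
Run \eqref{scheme} from $f,f_1,f_2$ with steps $h=t/n$, $h_1=t_1/n$, $h_2=t_2/n$. H\"older's inequality gives $h_1z_1^m+h_2z_2^m\le h(z_1+z_2)^m$ for $z_1,z_2\ge0$. Hence $\bar z=u_1^j+u_2^j$ satisfies
\[
\AI\bar z+h\bar z^m\ge U_1^{j-1}+U_2^{j-1}.
\]
By \eqref{comp} and induction, $U^j\le U_1^j+U_2^j$. Let $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm.general}}

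\step{1}{Boundary behaviour.} Take $t_1=T$ in \eqref{repr}. With \eqref{K2} this gives
\[
u^m(t)\ge\frac{q\,t^{mq}}{T^q-t^q}\,U(t)\ge c(t)\,\delta^\gamma .
\]
The left inequality in \eqref{repr}, for the solution restarted at $t_0$, gives $u^m(t)\le qU(t_0)/(t-t_0)$. By \eqref{boot}, the bound $u(t_0)\le C\delta^b$ therefore implies $u^m(t)\le C\delta^{\min\{b+s,\gamma\}}$, and the same bound for $u(t)$. Starting from $b=0$, finitely many iterations prove (i).

\step{2}{Rescaling.} Let $m\ge m_s$, and define
\[
\tau=q\log\frac T{T-t},\qquad w(\tau)=\frac{u^m(t)}{\theta(t)},\qquad\rho=w^p,\qquad V=\AI\rho .
\]
A dot denotes $\partial_\tau$. We have
\begin{equation}\label{resc}
\dot\rho=\rho-\A w,\qquad\dot V=V-w .
\end{equation}
By \eqref{known}, \eqref{Tbound} and $\int\rho w\le\|\rho\|_{H^*}\|w\|_H$,
\begin{equation}\label{bounds}
c\le\|\rho\|_{H^*}\le C,\qquad\|w\|_H+\|\rho\|_{1+m}\le C\qquad\text{for }\tau\ge1 .
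\end{equation}
The energy $\F(\rho)=\frac1{1+m}\int\rho^{1+m}-\frac12\|\rho\|_{H^*}^2$ satisfies
\begin{equation}\label{diss}
\dot\F=-\|\dot\rho\|_{H^*}^2=-\|V-w\|_H^2 .
\end{equation}
So $\F$ decreases to a finite limit $\F_\infty$. Consequently $\|\rho(\tau)-\rho(\tau')\|_{H^*}\to0$ as $\tau\to\infty$, uniformly for $|\tau-\tau'|\le2$.

\step{3}{From energy to relative error.} Let $\rho_1,\rho_2$ be two rescaled solutions and $f_i=\rho_i(\tau_i)$, with $\tau_i\ge1$. We claim that for every $\eta\in(0,1)$ there is $\eta'>0$, independent of $\tau_1,\tau_2$, such that
\begin{equation}\label{upgrade}
\|f_1-f_2\|_{H^*}\le\eta'\qquad\Longrightarrow\qquad V_1(\tau_1+1+\eta)\le e^\eta\,V_2(\tau_2+1).
\end{equation}
By H\"older's inequality and \eqref{bounds},
\[
\|f_1-f_2\|_{1+m}^2\le C\int(f_1-f_2)(f_1^m-f_2^m)\le C\eta' .
\]
Thus $T(|f_1-f_2|)^q\le C\sqrt{\eta'}$ by \eqref{Tbound}. By scaling, $U_{f_i}\big(q(1-e^{-r/q})\big)=e^{-r}V_i(\tau_i+r)$ for $r\ge0$. Lemma \ref{Lem.sub}, applied to $f_1\le f_2+|f_1-f_2|$, now gives \eqref{upgrade}.

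Taking $\rho_1=\rho_2=\rho$, we obtain
\begin{equation}\label{slow}
\sup_{|\tau'-\tau|\le1}\|V(\tau')/V(\tau)-1\|_\infty\to0\qquad\text{as }\tau\to\infty .
\end{equation}
Fix $h\in(0,1)$ and let $t_\pm=t\pm h(T-t)$. By \eqref{slow}, $U(t_\pm)=((1\mp h)^q+o(1))U(t)$ uniformly as $t\to T$. Applying \eqref{repr} on $(t,t_+)$ and on $(t_-,t)$ gives
\[
\frac{1-(1-h)^q}h-o(1)\le\frac{(T-t)u^m(t)}{U(t)}\le\frac{(1+h)^q-1}h+o(1).
\]
Letting $h\to0$ proves (ii). In rescaled variables it reads
\begin{equation}\label{wV}
\|w/V-1\|_\infty\to0,\qquad\text{hence}\qquad V=\AI\big[(1+o(1))V^p\big].
\end{equation}

\step{4}{Convergence.} If $m>m_s$, then $p<2^*-1$. Finitely many applications of HLS to \eqref{wV}, starting from the bound in $L^{2^*}$, show that $V$ is uniformly bounded. So in both cases of (iii), $V(\tau_n)$ is bounded in $L^\infty$ for some $\tau_n\to\infty$. By compactness of $\AI$, along a subsequence $V(\tau_n)\to S$ and $\rho(\tau_n)\to S^p$ in $L^2$. Then $S=\AI S^p$, $S\ne0$ by \eqref{bounds}, and $\F_\infty=\F(S^p)$.

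Apply \eqref{upgrade}, in both orders, to $\rho$ and the stationary solution $S^p$. With \eqref{slow} and \eqref{wV}, it shows that $\|\rho(\tau)/S^p-1\|_\infty$ is as small as we wish if $\tau$ is large and $\rho(\tau)$ lies in a small $H^*$-ball around $S^p$. While $\rho$ stays in such a ball and $\F>\F_\infty$, Lemma \ref{Lem.LS} and \eqref{diss} give
\[
-\frac{\rm d}{{\rm d}\tau}(\F-\F_\infty)^\vartheta\ge c\|\dot\rho\|_{H^*}.
\]
If $\F$ reaches $\F_\infty$, the solution is stationary from then on. Hence the length of the orbit after $\tau_n$, up to its exit from the ball, tends to zero with $n$. The orbit therefore never exits for large $n$, and $\rho(\tau)\to S^p$ in $H^*$. As just observed, this implies \eqref{separable}.\qed

\subsection{Proof of Theorem \ref{Thm.below}}

The semigroup $Q_r$ commutes with $\AI$, and $(Q_rz)^m\ge Q_r(z^m)$ by Jensen's inequality. Applying $Q_r$ to \eqref{scheme} and using \eqref{comp}, we find $U_{Q_ru_0}(t)\le Q_rU(t)$. Also $u_0\le Q_ru_0+r\|\Delta u_0\|_\infty$. Lemma \ref{Lem.sub} then gives $U(t')\le Q_rU(t)$, where $(t')^q=t^q+Cr$.

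For $t\ge T/2$, formula \eqref{repr} yields $U(t)-U(t')\le Cr\,u^m(t)$ and $U(t)\le C(T-t)u^m(t)$. By \eqref{subord},
\[
u(t)\le Cu^m(t)\int_0^\infty\min\{r,T-t\}\frac{\rd r}{r^{1+s}}=C(T-t)^{1-s}u^m(t).
\]
For $t<T/2$ the claim follows from the boundedness of $u$.\qed

\section{Bubble decomposition and pointwise estimates}\label{Sec.dec}

In Sections \ref{Sec.dec}--\ref{Sec.proof} the assumptions of Theorem \ref{Thm.main} are in force.

\subsection{No concentration at the boundary}

\begin{lemma}\label{Lem.bdry}
There is a compact set $\Omega_0\subset\Omega$ that contains the atoms of every weak limit of the measures $V(\tau)^{2^*}{\rm d}x$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
It suffices to exclude atoms in a neighbourhood of each $x_0\in\partial\Omega$. We may assume $x_0=0$ and $\Omega\subset\{x_1<0\}$. For the SFL this follows from convexity. For the RFL we first make a Kelvin transform with respect to an exterior ball tangent at $x_0$. Since $m=m_s$, this preserves both the scheme \eqref{scheme} and the measure $V^{2^*}{\rm d}x$.

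Let $\omega>0$ be small and $\ell\in(-\omega,0)$. Put $\Sigma=\{x_1>\ell\}$ and $d(x)=x_1-\ell$, and let $x^\ell$ be the reflection of $x$ in $\partial\Sigma$. The normal to $\partial\Omega$ is close to $e_1$ in $\Sigma$. Hence the reflection of the cap $\Omega\cap\Sigma$ lies in $\Omega$, and $\delta(z^\ell)\ge c\,d(z)$ for $z\in\partial\Omega\cap\Sigma$.

Run \eqref{scheme} up to time $T/2$, with $n$ large. By \eqref{K2}, $U^j\ge U^n\ge c\,\delta^\gamma$. For $j\ge1$ the function $u^j=((U^{j-1}-U^j)/h)^p$ is H\"older continuous and vanishes on $\partial\Omega$, so \eqref{subord} holds pointwise for $U^j$. Set
\[
\phi_r(x)=Q_rU^j(x)-Q_rU^j(x^\ell),\qquad D_j=\max_{\overline\Sigma}\phi_0\ge0 .
\]
We claim that in the cap
\begin{equation}\label{erf}
\phi_r\le D_j\,{\rm erf}\Big(\frac d{2\sqrt r}\Big)-c\,d\,\chi_{[1/2,1]}(r),
\end{equation}
with $c>0$ independent of $\omega$, $j$ and $n$.

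For the RFL, $\phi_r$ solves the heat equation in $\Sigma$ and vanishes on $\partial\Sigma$. Its datum is at most $D_j$, and is at most $-c$ on the reflection of a fixed interior ball. This gives \eqref{erf}.

For the SFL, $\phi_r$ solves the heat equation in the cap and is nonpositive on its boundary. So $\phi_r\le D_j\,{\rm erf}(d/2\sqrt r)$. For $r\le1$ we have $Q_rU^j\ge c\,\delta$, hence $\phi_r\le-c_1d$ on the boundary of the cap. By comparison, $\phi_r+c_1d\le(D_j+c_1\omega)\,{\rm erf}(d/2\sqrt r)$ for $r\le1$. This gives \eqref{erf} when $\omega$ is small.

If $D_j>0$, it is attained at a point $x$ of the cap. By \eqref{subord} and \eqref{erf},
\[
u^j(x)-u^j(x^\ell)\ge c\big(D_jd^{-2s}+d\big)\ge cD_j^{\frac1{1+2s}} .
\]
Since $u^j$ is uniformly bounded, the same holds for the difference of the $m$-th powers. Then \eqref{scheme} gives
\[
D_j+ch\,D_j^{\frac1{1+2s}}\le D_{j-1}.
\]
Thus $D_j$ lies below the implicit Euler approximation of $D'=-cD^{1/(1+2s)}$. As $\omega\to0$ we have $D_0\to0$, so for small $\omega$ the solution of this ODE vanishes before $T/2$. Letting $n\to\infty$, we get
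\begin{equation}\label{refl}
U(t,x)\le U(t,x^\ell)\qquad\text{for }x\in\Sigma
\end{equation}
at $t=T/2$. Restart the scheme at $T/2$. The bound $\phi_r\le D_j$ alone gives $D_j\le D_{j-1}$, so \eqref{refl} holds for all $t\ge T/2$.

By \eqref{refl}, an atom at a point $x$ with $x_1>-\omega/2$ forces an atom at $x^\ell$ for every $\ell\in(-\omega,-\omega/2)$. This is impossible for a finite measure.
\end{proof}

\subsection{Decomposition along sequences}

We give the parameter space the hyperbolic metric $(|{\rm d}\xi|^2+{\rm d}\lambda^2)/\lambda^2$.

\begin{lemma}\label{Lem.dec}
Every sequence $\tau_n\to\infty$ has a subsequence along which
\begin{equation}\label{dec}
\Big\|V-S-\sum_{j=1}^kB_{P_j}\Big\|_{2^*}\to0 .
\end{equation}
Here $k\ge0$ is fixed, and $0\le S\in L^{2^*}$ is a fixed solution of $S=\AI S^p$. The points $P_j=(\xi_j,\lambda_j)$ depend on $n$. They satisfy $\lambda_j\to0$ and ${\rm dist}(\xi_j,\Omega_0)\to0$, and their mutual hyperbolic distances tend to infinity.
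\end{lemma}

\begin{proof}
By (P2), $V(\tau_n)$ is bounded in $\dot H^s$. G\'erard's profile decomposition \cite{Ge} provides a subsequence and mutually diverging parameters $P_j$ with the following properties. The functions $\lambda_j^aV(\tau_n,\xi_j+\lambda_j\,\cdot)$ converge weakly to profiles $\psi_j$, and $\sum_j\E_0(\psi_j,\psi_j)<\infty$. The remainder after subtracting the first $J$ rescaled profiles tends to zero in $L^{2^*}$, as $n\to\infty$ and then $J\to\infty$.

Since $\Omega$ is bounded, a nonzero profile is either the weak limit $S$ of $V(\tau_n)$, or has $\lambda_j\to0$. In the latter case ${\rm dist}(\xi_j,\Omega_0)\to0$ by Lemma \ref{Lem.bdry}. The rescaled Green functions are then bounded by $\G_0$, and converge to $\G_0$ by (P3). Passing to the weak limit in \eqref{wV}, using local compactness, gives $S=\AI S^p$ and $\psi_j=\I\psi_j^p$. So each concentrating profile is a bubble. Each has energy $\mathsf I$, hence there are finitely many.
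\end{proof}

\subsection{Pointwise and interaction estimates}

Fix any decomposition with the properties listed in Lemma \ref{Lem.dec}. Write $B_j=B_{P_j}$ and
\[
\bar\rho=S^p+\sum_jB_j^p,\qquad\bar\rho_i=\bar\rho-B_i^p,\qquad Y_i=S+\sum_{j\ne i}B_j,\qquad
\epsilon_i=\lambda_i^{2a}+\int\bar\rho_iB_i .
\]
The number $\epsilon_i$ measures all the interactions of the $i$-th bubble. Since the parameters diverge from each other, we have $\epsilon_i\to0$, $\|\rho-\bar\rho\|_{1+m}\to0$ and $\|\min\{B_i,Y_i\}\|_{2^*}\to0$.

We call a sequence of functions $\Theta$ a \emph{small weight} if
\[
0\le\Theta\le C\Big(w+S+\sum_jB_j\Big)^{p-1}\qquad\text{and}\qquad\|\Theta\|_{N/2s}\to0 .
\]
For example, $|\rho-\bar\rho|^{1-m}$ and $\min\{B_i,Y_i\}^{p-1}$ are small weights.

\begin{lemma}\label{Lem.point}
The function $S$ is bounded, and
\begin{equation}\label{point}
w=(1+o(1))\Big(S+\sum_j\widetilde B_{P_j}\Big)\qquad\text{uniformly in }\Omega .
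\end{equation}
Moreover $\int|\rho-\bar\rho|=o\big(\int\bar\rho\big)$ and $\lambda_i^a\int\bar\rho\le C\epsilon_i$, and for every small weight
\begin{equation}\label{small}
\int\Theta B_iY_i=o(\epsilon_i).
\end{equation}
\end{lemma}

\begin{proof}
By real interpolation, $\I$ maps the Lorentz space $L^{1+m,r}$ to $L^{2^*,r}$ for every $r>0$. So \eqref{wV} gives $\|V\|_{2^*,r/p}\le C\|V\|_{2^*,r}^p$. By iteration, $V$ and $w$ are bounded in every $L^{2^*,r}$, and the same holds for $S$ and $B_j$. A small weight is therefore bounded in $L^{N/2s,1/2}$, and by interpolation it tends to zero in $L^{N/2s,1}$. Since $|x|^{-2a}\in L^{N/2a,\infty}$, we get $\|\I\Theta\|_\infty\to0$. Lemma \ref{Lem.3G} now gives, uniformly in $g\ge0$,
\begin{equation}\label{Kato}
\AI(\Theta\,\AI g)\le o(1)\AI g,\qquad\I(\Theta\,\I g)\le o(1)\I g .
\end{equation}

Similarly, for large $K$ the map $z\mapsto\AI(S^{p-1}\chi_{\{S>K\}}z)$ is a strict contraction of both $L^{2^*}$ and $L^\infty$. As $S$ differs from its image by a bounded function, $S$ is bounded.

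Let $\tilde\rho=S^p+\sum B_j^p\chi_{P_j}$ and $W=\AI\tilde\rho$. By (P1), $B_j\chi_{P_j}\le C\widetilde B_{P_j}$. Hence $|\rho-\tilde\rho|\le C\Theta\,(V+W)$, with the small weight $\Theta=|\rho-\tilde\rho|^{1-m}$. By \eqref{Kato}, $|V-W|\le o(1)(V+W)$, which proves \eqref{point}.

In particular $w\le C\I\bar\rho$. With $\Theta=|\rho-\bar\rho|^{1-m}$ we obtain
\[
\int|\rho-\bar\rho|\le C\int\Theta\,\I\bar\rho=C\int\bar\rho\,\I\Theta=o(1)\int\bar\rho .
\]
The bound $\lambda_i^a\int\bar\rho\le C\epsilon_i$ follows from $B_i\ge c\lambda_i^a$ in $\Omega$. Finally $Y_i\le\I\bar\rho_i$, so \eqref{Kato} gives $\int\Theta B_iY_i\le\int\bar\rho_i\,\I(\Theta B_i)\le o(1)\int\bar\rho_iB_i$.
\end{proof}

The next lemma says that, seen from one bubble, the rest of the solution lives on a set of negligible measure.

\begin{lemma}\label{Lem.exc}
Fix $i$, and let $f=w/B_i-1$ and ${\rm d}\sigma=B_i^{p+1}{\rm d}x$ on $\RR^N$. For every fixed $\eta\in(0,1]$,
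\begin{equation}\label{exc}
\int\big|\rho\chi_{\{|f|>\eta\}}-\bar\rho_i\big|B_i=o(\epsilon_i),\qquad\int_{\{|f|>\eta\}}(1+|f|)\rd\sigma=o(\epsilon_i).
\end{equation}
\end{lemma}

\begin{proof}
By (P3), $B_j-C\lambda_j^a\le\widetilde B_{P_j}\le B_j$. So for large $n$, \eqref{point} gives
\[
\{f<-\eta\}\subset\{|x-\xi_i|\ge c_\eta\},\qquad\{f>\eta\}\subset E:=\{Y_i\ge\eta B_i/2\}.
\]
The first set has $\sigma$-measure $O(\lambda_i^N)=o(\epsilon_i)$. Consider the small weight $\Theta=|\rho-\bar\rho|^{1-m}+\min\{B_i,Y_i\}^{p-1}$. On $E$ we have
\[
\big|\rho\chi_{\{|f|>\eta\}}-\bar\rho_i\big|+B_i^p\le|\rho-\bar\rho|+CB_i^p\le C_\eta\Theta Y_i .
\]
Outside $E$ we have $\bar\rho_i\le Y_i^p\le\Theta Y_i$ and $\rho\chi_{\{|f|>\eta\}}\le B_i^p\chi_{\{f<-\eta\}}$. Now \eqref{small} gives the first claim, and also $\sigma\{|f|>\eta\}=o(\epsilon_i)$. Since $\int_{\{|f|>\eta\}}(1+f)^p\rd\sigma\le C\epsilon_i$ and $p>1$, H\"older's inequality gives the second claim.
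\end{proof}

\section{The motion of the bubbles}

\subsection{Choice of the parameters}

Let $D_0=\lambda\partial_\lambda$ and $D_l=\lambda\partial_{\xi_l}$ for $1\le l\le N$. For $B=B_P$ put $Z_l=D_lB$ and ${\rm d}\sigma=B^{p+1}{\rm d}x$. Then $(-\Delta)^sZ_l=pB^{p-1}Z_l$ and $\int B^pZ_l=0$, and all $D$-derivatives of $B$ are bounded by multiples of $B$.

Under stereographic projection, $\sigma$ becomes a uniform measure on $\mathbb S^N$, and the functions $Z_l/(aB)$ become the coordinates. If $g_n$ denotes the component of $g$ in the spherical harmonics of degree $n$, then, see \cite{Be},
\begin{equation}\label{spec}
\E_0(Bg,Bg)=\sum_{n\ge0}\nu_n\|g_n\|^2_{L^2(\sigma)},\qquad\nu_0=1,\qquad\frac{\nu_{n+1}}{\nu_n}=\frac{2n+N+2s}{2n+N-2s}.
\end{equation}
In particular $\nu_1=p<\nu_2$, and $\E_0(Z_l,Z_{l'})=\mathsf h\,\delta_{ll'}$ with $\mathsf h=pa^2\mathsf I/(N+1)$.

For $Z=B$ or $Z=Z_l$ define
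\[
\widehat Z=Z-\AI(-\Delta)^sZ=\int\HH(\cdot,y)(-\Delta)^sZ(y)\rd y .
\]
Suppose that $\xi$ stays in a compact subset of $\Omega$ and $\lambda\to0$. The region away from $\xi$ contributes $O(\lambda^{ap})$ to this integral. So (P3) gives, uniformly in $\RR^N$,
\begin{equation}\label{hat}
\widehat B=\mathsf A\lambda^a\big(\HH(\cdot,\xi)+o(1)\big),\qquad\widehat Z_0=a\widehat B+o(\lambda^a),\qquad|\widehat Z_l|\le C\lambda^a .
\end{equation}

We locate the bubbles as critical points of
\[
\Psi(\tau,P)=\int V(\tau)B_P^p .
\]
The model function is $I(P,P')=\int B_{P'}B_P^p=\mathsf I-\frac12\E_0(B_P-B_{P'},B_P-B_{P'})$. It attains its maximum only at $P=P'$, with Hessian $-\mathsf h\,{\rm Id}$. It tends to zero, with its derivatives, as the distance from $P$ to $P'$ diverges. Fix $\mathsf I'\in(0,\mathsf I)$ such that $P'$ is its only critical point in $\{I(\cdot,P')\ge\mathsf I'\}$.

Along a sequence as in Lemma \ref{Lem.dec},
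\[
\Psi(\tau_n,P)=\int SB_P^p+\sum_jI(P,P_j)+o(1),
\]
uniformly in $P$ and together with two $D$-derivatives. The first term is $O(\lambda^a)$. Hence there is exactly one critical point near each $P_j$, at distance $o(1)$, and \emph{from now on we take it as $P_j$}. There is no other critical point with $\Psi\ge\mathsf I'$ and $\lambda\to0$. If $S=0$, there is no other critical point with $\Psi\ge\mathsf I'$ at all.

Arguing by contradiction, we find $\lambda_0,\tau_0>0$ with the following property. If $\tau\ge\tau_0$, every critical point with $\lambda\le\lambda_0$ and $\Psi\ge\mathsf I'$ has $\Psi>\mathsf I'$ and Hessian at most $-\frac{\mathsf h}2{\rm Id}$. Define
\[
\B(\tau)=\{P:\ \lambda<\lambda_0,\ \Psi(\tau,P)\ge\mathsf I',\ D\Psi(\tau,P)=0\}.
\]
Since $V$ is bounded and has bounded support, this set is relatively compact in $\RR^N\times(0,\infty)$, locally uniformly in $\tau$, and hence finite. By the implicit function theorem its points move on $C^1$ curves, which can begin or end only at $\lambda=\lambda_0$ or $\tau=\tau_0$.

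\smallskip\noindent\textit{Convention.} In this section $o(\cdot)$ refers to $P\in\B(\tau)$ with $\tau\to\infty$ and $\lambda\to0$. Along a subsequence, any such $P$ is one of the $P_i$. The estimates of Section \ref{Sec.dec} therefore apply uniformly.

\smallskip
Differentiating $D\Psi=0$ and using \eqref{resc}, we find that the velocity $\mathsf v=(\dot\lambda/\lambda,\dot\xi/\lambda)$ solves
\begin{equation}\label{vel}
(\mathsf h\,{\rm Id}+o(1))\,\mathsf v=\mathsf F,\qquad\mathsf F_l=p\int(V-w)B^{p-1}Z_l .
\end{equation}
In particular $\mathsf v=o(1)$ by \eqref{wV}. Let $f=w/B-1$. Since $p\int VB^{p-1}Z_l=\int\rho(Z_l-\widehat Z_l)$, we have the exact identity
\begin{equation}\label{force}
\mathsf F_l=\int\big[(1+f)^p-1-pf\big]\frac{Z_l}B\rd\sigma-\int\rho\widehat Z_l .
\end{equation}

\subsection{The error near a single bubble}

We need a version of $\epsilon_i$ that does not depend on a decomposition. For $P\in\B(\tau)$ put
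\[
\varepsilon=\lambda^{2a}+\int_{\{w>2B\}}\rho B .
\]
By Lemma \ref{Lem.exc}, $\varepsilon=(1+o(1))\epsilon_i$ when $P=P_i$, and this remains true if $2$ is replaced by $3/2$. Over a time interval of length one, $w$ and $B_{P(\tau)}$ change by uniform factors $1+o(1)$. Hence, along a curve,
\begin{equation}\label{epsslow}
\varepsilon(\tau')\le(1+o(1))\,\varepsilon(\tau)\qquad\text{for }|\tau-\tau'|\le1 .
\end{equation}

\begin{proposition}[Local error estimate]\label{Prop.local}
We have $\int\min\{f^2,1\}\rd\sigma=o(\varepsilon)$.
\end{proposition}

\begin{proof}
Fix a small $\eta>0$. Let $T_\eta$ be the truncation at the levels $\pm\eta$, and put $g=T_\eta f$ and $X=\int g^2\rd\sigma$. By \eqref{exc} we have $X=o(1)$, and it suffices to prove that $X\le C\eta\varepsilon$ eventually. The constants $c,C$ below do not depend on $\eta$.

\step{1}{Low modes.} By \eqref{exc}, Lemma \ref{Lem.point} and \eqref{hat},
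\begin{equation}\label{lin}
\int\Big(|(1+f)^p-1-pg|+|f-g|\Big)\rd\sigma\le C(X+\varepsilon),\qquad\int\rho\big(\widehat B+|\widehat Z_l|\big)\le C\varepsilon .
\end{equation}
So $|\mathsf v|\le C(X+\varepsilon)$ by \eqref{force}. The condition $D_l\Psi=0$ reads $\int(\rho-B^p)Z_l=\int\rho\widehat Z_l$. With \eqref{lin}, it gives $\|g_1\|_{L^2(\sigma)}\le C(X+\varepsilon)$.

Let $y=\Psi(\tau,P(\tau))-\mathsf I=o(1)$. Then
\[
y=\int(\rho-B^p)B-\int\rho\widehat B=p\int g\rd\sigma+O(X+\varepsilon).
\]
Since $P$ is a critical point,
\begin{equation}\label{ydot}
\dot y=\int(V-w)B^p=y-\int f\rd\sigma=(1-m)y+O(X+\varepsilon).
\end{equation}
These bounds on $g_0$ and $g_1$, inserted in \eqref{spec}, give
\begin{equation}\label{gap}
\E_0(Bg,Bg)\ge\nu_2X-Cy^2-o(X+\varepsilon).
\end{equation}

\step{2}{A truncated energy.} Define
\[
J=\int\Phi(f)\rd\sigma+\eta\int\rho\widehat B,\qquad\Phi(r)=p\int_0^r(1+z)^{p-1}T_\eta z\rd z .
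\]
By \eqref{exc} and \eqref{lin}, $cX\le J\le CX+C\eta\varepsilon$. We test \eqref{resc} with
\[
\psi=Bg+\eta\widehat B=B(g+\eta)-\eta\AI B^p .
\]
The function $B(g+\eta)=\min\{(w-(1-\eta)B)_+,2\eta B\}$ is nonnegative, lies in $\dot H^s$ and vanishes outside $\Omega$. So $\psi\in H$, and (P2) gives
\[
\E(w,\psi)\ge\E_0(w,B(g+\eta))-\eta\int wB^p=\E_0(w,Bg)\ge\int g\rd\sigma+\E_0(Bg,Bg).
\]
For the last inequality write $w=B+Bg+B(f-g)$ and use the identity
\[
\E_0(Bf_1,Bf_2)=\int f_1f_2\rd\sigma+c\iint\frac{(f_1(x)-f_1(z))(f_2(x)-f_2(z))}{|x-z|^{N+2s}}B(x)B(z)\rd x\rd z .
\]
For $f_1=f-g$ and $f_2=g$ both terms are nonnegative, because these are nondecreasing functions of $f$ that vanish at $f=0$.

With $P$ frozen, the derivative of $J$ is $\int\dot\rho\,\psi$. For a.e. $\tau$,
\begin{align*}
\int\dot\rho\,\psi=\int\rho\psi-\E(w,\psi)&\le\int\big((1+f)^p-1\big)g\rd\sigma-\E_0(Bg,Bg)+\eta\int\rho\widehat B\\
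&\le(p+C\eta)X-\E_0(Bg,Bg)+C\eta\varepsilon .
\end{align*}
The motion of $P$ contributes $o(1)|\mathsf v|=o(X+\varepsilon)$ to $\dot J$, since
\[
D_lJ=\int\big[(p+1)\Phi(f)-p(1+f)^pg\big]\frac{Z_l}B\rd\sigma+\eta\int\rho\widehat Z_l=o(1).
\]
Recall that $\nu_2>p$. For small $\eta$, \eqref{gap} and \eqref{ydot} therefore give
\begin{equation}\label{Jdot}
\dot J\le-cJ+Cy^2+C\eta\varepsilon,\qquad\frac{\rm d}{{\rm d}\tau}y^2\ge2(1-m)y^2-o(J+\varepsilon).
\end{equation}
For a large constant $K$, the function $\Xi=J-Ky^2=o(1)$ then satisfies
\begin{equation}\label{Xi}
\dot\Xi\le-c(J+y^2)+C\eta\varepsilon\le-c_0|\Xi|+C\eta\varepsilon .
\end{equation}

\step{3}{Integration in time.} Let $P_n\in\B(\tau_n)$ with $\tau_n\to\infty$ and $\lambda_n\to0$, and set $L_n=(2a+1)|\log\lambda_n|/c_0$. We have $\mathsf I'\le\mathsf A\lambda_n^a\|V(\tau_n)\|_\infty$, so \eqref{slow} gives $L_n=o(\tau_n)$. Since $\mathsf v=o(1)$, the curve through $P_n$ exists for $|\tau-\tau_n|\le L_n$ and satisfies $\lambda\le\lambda_n^{1/2}$ there. Thus \eqref{Xi} holds on this interval, and by \eqref{epsslow}
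\[
\varepsilon(\tau)\le2e^{c_0|\tau-\tau_n|/2}\varepsilon(\tau_n).
\]
Integrate $\dot\Xi\le-c_0\Xi+C\eta\varepsilon$ from the left endpoint, and $\dot\Xi\le c_0\Xi+C\eta\varepsilon$ up to the right endpoint. Since $\varepsilon(\tau_n)\ge\lambda_n^{2a}$, we get for large $n$
\[
|\Xi(\tau)|\le Ce^{-c_0L_n}+C\eta\varepsilon(\tau_n)\le C\eta\varepsilon(\tau_n)\qquad\text{for }|\tau-\tau_n|\le1 .
\]
By \eqref{Xi}, $\int_{\tau_n-1}^{\tau_n}(J+y^2)\rd\tau\le C\eta\varepsilon(\tau_n)$. The first inequality in \eqref{Jdot} now gives $J(\tau_n)\le C\eta\varepsilon(\tau_n)$, as required.
\end{proof}

\subsection{The law of motion}

Given a decomposition, define
\[
\mathsf f_i=\int\bar\rho_i\,\AI B_i^p-\int B_i^p\widehat B_i .
\]
The first term is the interaction with the rest of the solution, and the second is the effect of the boundary.

\begin{proposition}\label{Prop.law}
Along a sequence as in Lemma \ref{Lem.dec}, with constants that may depend on $S$,
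\begin{equation}\label{flower}
|\dot\xi_i|\le C\lambda_i\epsilon_i,\qquad\mathsf f_i\ge c\,\epsilon_i-C\lambda_i^{2a}.
\end{equation}
If moreover $\lambda_i\le C\min_j\lambda_j$, then
\begin{equation}\label{law}
\frac{\dot\lambda_i}{\lambda_i}=\frac a{\mathsf h}\,\mathsf f_i+o(\epsilon_i).
\end{equation}
\end{proposition}

\begin{proof}
In \eqref{force}, use Proposition \ref{Prop.local} on $\{|f|\le1\}$ and Lemma \ref{Lem.exc} on $\{|f|>1\}$. With Lemma \ref{Lem.point} we obtain
\[
\mathsf F_l=\int\bar\rho_iZ_l-\int\bar\rho\,\widehat Z_l+o(\epsilon_i)=O(\epsilon_i).
\]
This gives the bound for $\dot\xi_i$.

Let $\Omega_1\subset\Omega$ be a compact neighbourhood of $\Omega_0$. In $\Omega_1$ we have $\AI B_i^p\ge cB_i\ge c\lambda_i^a$. Outside $\Omega_1$ we have $B_i\le C\lambda_i^a$. Also $\int\bar\rho_i\le C\int_{\Omega_1}\bar\rho_i$, because $S$ is either zero or positive in $\Omega$. Hence $\int\bar\rho_i\AI B_i^p\ge c\int\bar\rho_iB_i$, and \eqref{flower} follows from \eqref{hat}.

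Now let $\lambda_i\le C\min_j\lambda_j$, and fix $R>0$. On the ball $\{|x-\xi_i|\le R\lambda_i\}$, every $B_j$ varies by a bounded factor. Since $\int B_i^pB_j\to0$ for $j\ne i$ and $S$ is bounded, $Y_i\le B_i$ on this ball for large $n$. By \eqref{small}, the ball contributes $o(\epsilon_i)$ to $\int\bar\rho_iB_i$. Outside the ball, $|Z_0-aB_i|\le2aR^{-2}B_i$. Letting $R\to\infty$, we get $\int\bar\rho_iZ_0=a\int\bar\rho_iB_i+o(\epsilon_i)$. By \eqref{hat}, $\mathsf F_0=a\mathsf f_i+o(\epsilon_i)$, and \eqref{vel} gives \eqref{law}.
\end{proof}

\section{Proof of Theorem \ref{Thm.main}. Extinction rates}\label{Sec.proof}

If $\liminf\|V(\tau)\|_\infty<\infty$, then (I) holds by Theorem \ref{Thm.general}. So assume that $\|V(\tau)\|_\infty\to\infty$. By \eqref{point}, every decomposition has $k\ge1$. Hence
\[
\lambda_{\min}(\tau)=\min\{\lambda:P\in\B(\tau)\}
\]
is defined and continuous for large $\tau$, and tends to zero. We measure how unbalanced the solution is by the continuous function
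\[
\mathcal R(\tau)=\lambda_{\min}^{-a}\int\rho .
\]
We write $\Lambda_i=\lambda_i^a$ and $\mathsf c=a^2\mathsf A^2/\mathsf h=(N+1)\mathsf A^2/(p\mathsf I)$.

\subsection{The energy inequality at balanced times}

\begin{lemma}\label{Lem.bal}
Fix $K>0$, and let $\tau\to\infty$ through times at which $\mathcal R\le K$. Then $\B(\tau)$ eventually consists of exactly $k=N\F_\infty/(s\mathsf I)$ points, and \eqref{point} holds with $S=0$. The scales are comparable, the centres are uniformly separated, and $\mathcal R=(\mathsf A+o(1))\sum_i\Lambda_i/\Lambda_{\min}$. Moreover
\begin{gather}
\dot\Lambda_i/\Lambda_i=-\mathsf c\,\Lambda_i(M(\xi)\Lambda)_i+o(|\Lambda|^2),\qquad|\dot\xi|\le C|\Lambda|^{2+1/a},\label{ode}\\
\sum_i\dot\Lambda_i/\Lambda_i\le o(|\Lambda|^2).\label{prod}
\end{gather}
\end{lemma}

\begin{proof}
It is enough to argue along a sequence as in Lemma \ref{Lem.dec}. By Lemma \ref{Lem.point},
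\[
\int\rho=(1+o(1))\Big(\int S^p+\mathsf A\sum_i\Lambda_i\Big).
\]
So $S=0$, the scales are comparable, and the formula for $\mathcal R$ holds. By \eqref{wV} and \eqref{dec}, $\F_\infty=(\frac1{1+m}-\frac12)k\mathsf I=\frac sNk\mathsf I$.

Let $W=\sum_j\AI B_j^p$ and $\epsilon=\sum_i\epsilon_i$. By the symmetry of $\G$,
\[
\mathsf f_i=\int B_i^p(W-B_i),\qquad\|W\|_H^2=k\mathsf I+\sum_i\mathsf f_i .
\]
Since $\frac12\|\rho\|_{H^*}^2\ge\int\rho W-\frac12\|W\|_H^2$,
\begin{equation}\label{Fup}
\F(\rho)\le\int\Big(\frac p{p+1}w^{p+1}-w^pW\Big)+\frac12\|W\|_H^2 .
\end{equation}
Partition $\RR^N$ into sets $O_i$ on which $B_i=\max_jB_j$. On $O_i$ we have $0\le w,W\le CB_i$. By Taylor's formula, the integrand in \eqref{Fup} equals there
\[
-\frac{B_i^{p+1}}{p+1}-B_i^p(W-B_i)+O\Big(B_i^{p-1}\big[(w-B_i)^2+(W-B_i)^2\big]\Big).
\]

We claim that the remainder has integral $o(\epsilon)$ over $O_i$. For the term with $w-B_i$, this is Proposition \ref{Prop.local}. For the other term, use $|W-B_i|\le Y_i+\min\{B_i,C\lambda_i^a\}$. The function $Y_iB_i^{p-2}\chi_{O_i}$ is a small weight, because $Y_i/B_i\le k$ on $O_i$ and $\int Y_iB_i^p\to0$. So $\int_{O_i}B_i^{p-1}Y_i^2=o(\epsilon)$ by \eqref{small}. Finally
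\[
\int B_i^{p-1}\min\{B_i,\lambda_i^a\}^2\le\lambda_i^a\int B_i^p\min\{1,\lambda_i^a/B_i\}=o(\lambda_i^{2a}).
\]

Outside $O_i$, the two main terms are bounded by $C\min\{B_i,Y_i\}^{p-1}B_iY_i$. By \eqref{small} we may integrate them over $\RR^N$, at a cost $o(\epsilon)$. Since $\frac12-\frac1{p+1}=\frac sN$, we arrive at
\[
\F(\rho)\le\F_\infty-\frac12\sum_i\mathsf f_i+o(\epsilon).
\]
But $\F(\rho)\ge\F_\infty$, so
\begin{equation}\label{sumf}
\sum_i\mathsf f_i\le o(\epsilon).
\end{equation}
With \eqref{flower} this gives $\epsilon\le C|\Lambda|^2$. On the other hand,
\[
\int B_j^pB_i\ge c|\Lambda|^2(\lambda_{\min}+|\xi_i-\xi_j|)^{-2a}.
\]
Hence the centres stay separated. For separated centres, \eqref{hat} and the concentration of $B_j^p$ give $\mathsf f_i=-\mathsf A^2\Lambda_i(M(\xi)\Lambda)_i+o(|\Lambda|^2)$. Now \eqref{ode} and \eqref{prod} follow from Proposition \ref{Prop.law} and \eqref{sumf}.
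\end{proof}

\subsection{Conclusion of the proof}

\step{1}{There are arbitrarily large balanced times.} Let $\tau_n$ be the first time, after a fixed large one, at which $\lambda_{\min}=1/n$. The curve that realizes the minimum, say $P_1$, has $\dot\lambda_1(\tau_n)\le0$. Along a subsequence, \eqref{law} and \eqref{flower} give $\epsilon_1\le C\lambda_1^{2a}$. By Lemma \ref{Lem.point}, $\mathcal R(\tau_n)\le K_1$ for some constant $K_1$.

\step{2}{All large times are balanced.} Near $\Omega_0$, the function $\G$ is bounded below and $\HH$ is bounded above. So there is $K_0>1$ such that
\begin{equation}\label{push}
-(M(\xi)\Lambda)_i\ge\Lambda_i\qquad\text{whenever}\quad\max_j\Lambda_j\ge K_0\Lambda_i .
\end{equation}
Let $\mathcal P=\prod_i(\Lambda_i/\Lambda_{\min})$. By Step 1 and Lemma \ref{Lem.bal}, $\mathcal P(\tau_n)\le K_2$ for some $K_2\ge K_0^k$. Put $K=K_1+3k\mathsf AK_2$. Take $n$ large, and consider the maximal interval starting at $\tau_n$ on which $\mathcal R\le K$. Lemma \ref{Lem.bal} applies on this interval.

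Wherever $\mathcal P>K_2$, condition \eqref{push} holds for the smallest bubble. Then \eqref{ode} and \eqref{prod} give, almost everywhere on that set,
\[
\frac{\rm d}{{\rm d}\tau}\log\mathcal P\le-k\,\mathsf c\,\Lambda_{\min}^2+o(|\Lambda|^2)<0 .
\]
Hence $\mathcal P\le K_2$ on the whole interval, and so $\mathcal R\le2k\mathsf AK_2<K$. The interval is therefore unbounded. Lemma \ref{Lem.bal} now applies at all large times. This proves \eqref{bubbling} and the stated properties of the curves $P_i$.

\step{3}{The least eigenvalue.} Suppose that $\xi(\tau)$ has a limit point $\xi^*$ with $\mu^*=\mu(\xi^*)\ne0$. Let $e$ be a corresponding positive eigenvector, and put $z=\sum_ie_i/\Lambda_i$. Then $z\asymp|\Lambda|^{-1}\to\infty$. By \eqref{ode},
\begin{equation}\label{zdot}
\dot z=\mathsf c\,\langle M(\xi)\Lambda,e\rangle+o(|\Lambda|).
\end{equation}
For large $\tau$, and while $\xi$ stays in a small neighbourhood of $\xi^*$, we get $z\dot z/\mu^*\asymp1$. So $z$ is monotone and $|\dot\xi|\le Cz^{-1-1/a}|\dot z|$. The total displacement of $\xi$ is then at most $C\sup z^{-1/a}=o(1)$.

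Starting at a large time at which $\xi$ is close to $\xi^*$, we conclude that $\xi$ never leaves the neighbourhood and converges to $\xi^*$. Since $z\to\infty$, necessarily $\mu^*>0$ and $z^2\asymp\tau$.

If there is no such limit point, then $\mu(\xi(\tau))\to0$. This forces $k\ge2$, since $\HH>0$. Define $z$ with the positive unit eigenvector $e(\xi(\tau))$, which depends on $\xi$ in a Lipschitz way. The additional term in \eqref{zdot} is $O(|\dot\xi|/|\Lambda|)=o(|\Lambda|)$. Thus $z\dot z\to0$ and $z^2=o(\tau)$. Since $\tau\sim q|\log(T-t)|$, this is case (b).

\step{4}{Exact rates.} Suppose that $\xi\to\xi^*$ with $\mu^*>0$. The vector $\zeta=\sqrt\tau\,\Lambda$ stays in a compact subset of $(0,\infty)^k$. The function
\[
\Upsilon(\zeta)=\frac{\mathsf c}2\langle M(\xi^*)\zeta,\zeta\rangle-\frac12\sum_i\log\zeta_i
\]
is strictly convex and proper on $(0,\infty)^k$. By \eqref{ode},
\[
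\frac{{\rm d}\log\zeta_i}{{\rm d}\log\tau}=-\zeta_i\partial_i\Upsilon+o(1),\qquad
\frac{{\rm d}\Upsilon}{{\rm d}\log\tau}=-\sum_i(\zeta_i\partial_i\Upsilon)^2+o(1).
\]
Hence $\zeta$ converges to the unique critical point of $\Upsilon$, characterized by $\zeta_i(M(\xi^*)\zeta)_i=1/(2\mathsf c)$. This is case (a), with $\kappa=\lim\zeta/\sqrt q$.\qed

\subsection{Proof of Corollary \ref{Cor.rate}}

In case (I), $w$ is bounded and the limit is zero. In case (II), \eqref{bubbling} gives $\|w\|_\infty\sim b_{N,s}/\Lambda_{\min}$. Since $\|u\|_\infty=(\theta\|w\|_\infty)^p$ and $q=\frac{N+2s}{4s}$, the first two claims follow from (a) and (b).

On star-shaped domains \eqref{LE} has no solution when $m=m_s$, by \cite{RS2} for the RFL and \cite{BCPS} for the SFL. So (II) holds. Finally,
\[
\frac sNk\mathsf I=\F_\infty\le\sup_{c>0}\F(cu_0)=\frac sN\Big(\frac{\|u_0\|_{1+m}}{\|u_0\|_{H^*}}\Big)^{N/s}.
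\]
The last assumption therefore forces $k=1$, which excludes (b).\qed

\section{Appendix}

We include proofs of two inequalities of standard type, in the form used above.

\subsection{A three-point inequality for the Green function}

\begin{lemma}\label{Lem.3G}
Under {\rm(P1)},
\[
\G(x,y)\G(y,z)\le C\,\G(x,z)\big(\G_0(x,y)+\G_0(y,z)\big).
\]
The same inequality holds with $\G_0$ in place of $\G$.
\end{lemma}

\begin{proof}
Let $r(x,y)=\max\{|x-y|,\delta(x),\delta(y)\}$. By (P1),
\[
\G(x,y)\asymp\G_0(x,y)\,\frac{\delta^\gamma(x)\delta^\gamma(y)}{r(x,y)^{2\gamma}}.
\]
By symmetry we may assume $|x-y|\le|y-z|$. Then $\G_0(y,z)\le C\G_0(x,z)$, which proves the second claim. Also $r(x,z)\le2r(y,z)$ and $\delta(y)\le r(x,y)$, and the first claim follows.
\end{proof}

\subsection{A \L ojasiewicz--Simon inequality}

\begin{lemma}\label{Lem.LS}
Under the assumptions of Theorem \ref{Thm.general}, let $S$ solve \eqref{LE}. There are $\vartheta\in(0,\frac12]$ and $C>0$ such that, if $\|\rho/S^p-1\|_\infty$ is small enough,
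\[
|\F(\rho)-\F(S^p)|^{1-\vartheta}\le C\|\rho^m-\AI\rho\|_2 .
\]
\end{lemma}

\begin{proof}
We follow Simon's reduction \cite{Si}. Write $\rho=S^p(1+y)$, regard $\F$ as a function of $y$, and let $\|\cdot\|$ be the norm of $\mathcal X=L^2(S^{p+1}{\rm d}x)$. The gradient of $\F$ in $\mathcal X$ is
\[
\mathcal G(y)=(1+y)^m-\mathcal K(1+y)=\frac{\rho^m-\AI\rho}S,\qquad\mathcal Ky=\frac{\AI(S^py)}S .
\]
The operator $\mathcal K$ is compact and self-adjoint in $\mathcal X$, and bounded in $L^\infty$. By HLS, \eqref{boot} and $S\ge c\,\delta^\gamma$, some power of $\mathcal K$ maps $\mathcal X$ to $L^\infty$.

Let $\Pi$ be the orthogonal projection onto $\ker(m-\mathcal K)$, which is thus a finite-dimensional subspace of $L^\infty$. Then $m-\mathcal K+\Pi$ is invertible both in $\mathcal X$ and in $L^\infty$. Hence $\mathcal N=\mathcal G+\Pi$ has an analytic inverse near $0$ in $L^\infty$. For $y,y'$ small in $L^\infty$,
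\[
\|\mathcal G(y)-\mathcal G(y')-(m-\mathcal K)(y-y')\|\le C(\|y\|_\infty+\|y'\|_\infty)\|y-y'\| .
\]
Take $y'=\mathcal N^{-1}(\Pi y)$, so that $\mathcal N(y)-\mathcal N(y')=\mathcal G(y)$. We obtain
\[
\|y-y'\|+\|\mathcal G(y')\|\le C\|\mathcal G(y)\|,\qquad|\F(y)-\F(y')|\le C\|\mathcal G(y)\|^2 .
\]
The classical \L ojasiewicz gradient inequality, for the analytic function $\F\circ\mathcal N^{-1}$ on $\ker(m-\mathcal K)$, gives $|\F(y')-\F(0)|^{1-\vartheta}\le C\|\mathcal G(y')\|$. Since $S$ is bounded, $\|\mathcal G(y)\|\le C\|\rho^m-\AI\rho\|_2$, and the lemma follows.
\end{proof}

\end{document}
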